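\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\mes}{mes}
\def\le{\leqslant}\def\ge{\geqslant}
\def\e{{\mathbf{\,e}}}
\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\va{\mathbf a}\def\vx{\mathbf x}\def\vy{\mathbf y}\def\vz{\mathbf z}
\def\bxi{\bm{\xi}}\def\bdelta{\bm{\delta}}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cJ{\mathcal J}\def\cM{\mathcal M}\def\cS{\mathcal S}

\begin{document}

\title[Local mean values of Weyl sums]{The order of magnitude of local mean values of Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor $N^{o(1)}$, the largest $2s$-th moment of a Weyl sum of length $N$ and degree $d\ge4$ over a cube of side $\delta$. The result holds for all real $s>0$ and all $0<\delta\le1$, with or without bounded weights. For $d=2,3$ it holds outside an explicit range. In every degree we prove Wooley's extended main conjecture for all boxes with non-increasing side lengths, and in particular for cubes.
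\end{abstract}

\subjclass[2020]{Primary: 11L15; Secondary: 11L07, 42B15}
\keywords{Weyl sum, mean value theorem, small box, decoupling}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $d\ge 2$, write $P_{\vx}(n)=x_1n+\ldots+x_dn^d$ and $\e(z)=\exp(2\pi iz)$, and consider the Weyl sums
$$
S_d(\vx;\va,N)=\sum_{n=1}^N a_n\e(P_{\vx}(n)),\qquad |a_n|\le1 .
$$
By the work of Bourgain, Demeter and Guth~\cite{BDG} and of Wooley~\cite{Wool1,Wool2}, their $2s$-th moment over the unit torus is at most $N^{s+o(1)}+N^{2s-s(d)+o(1)}$, where $s(d)=d(d+1)/2$. The first term reflects square-root cancellation, and the second comes from the peak at the origin.

Brandes, Chen and Shparlinski~\cite{BCS} have studied the same moments over a small cube. They gave a variety of upper and lower bounds, and asked how the true size passes from one behaviour to the other as the cube shrinks. Here we answer this question for all $d\ge4$. It turns out that there is only one further source of large values, namely the peaks at the origin of the initial segments of the sum.

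\subsection{Set-up}
For $\bdelta\in(0,1]^d$, $\bxi\in\R^d$ and real $s>0$, put
$$
I_{s,d}(\bdelta,\bxi;\va,N)=\int_{\bxi+[0,\delta_1]\times\cdots\times[0,\delta_d]}|S_d(\vx;\va,N)|^{2s}\,d\vx .
$$
Let $I^*_{s,d}(\bdelta;N)$ be the supremum of this integral over all $\bxi$ and all weights with $\|\va\|_\infty\le1$. As in~\cite{BCS}, let $I^\sharp_{s,d}(\bdelta;N)$ and $I^\flat_{s,d}(\bdelta;N)$ be the supremum and the infimum over $\bxi$ when $\va=\bm1$. Thus $I^\flat\le I^\sharp\le I^*$. For a cube we write $\delta$ in place of $\bdelta=(\delta,\ldots,\delta)$. Since $\bxi$ can be absorbed in the weights, $I^*_{s,d}(\delta;N)$ is the supremum of the quantities $I^{(0)}_{s,d}(\delta;\va,N)$ of~\cite{BCS}.

\subsection{Notation}
The symbols $O$, $\ll$, $\gg$ and $\asymp$ have their usual meaning, and $N^{o(1)}$ denotes a quantity lying between $N^{-\varepsilon}$ and $N^\varepsilon$ for every $\varepsilon>0$ once $N$ is large. Estimates may depend on $d$ and $s$, but are always uniform in $\bdelta$, $\bxi$ and $\va$. We write $\mes$ for Lebesgue measure, $\|x\|$ for the distance to the nearest integer, $x_+=\max\{x,0\}$ and $\gamma_r(t)=(t,t^2,\ldots,t^r)$. An interval whose left endpoint exceeds its right endpoint is empty.

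\section{What is known and what is expected}

\subsection{State of the art}
For $s\le s(d)/2$, it is shown in~\cite[Theorem~3.1]{BCS} that
\begin{equation}\label{eq:BCS}
I^*_{s,d}(\delta;N)\le N^{s+o(1)}
\begin{cases}
\delta^{d-1/2}+\min\{\delta^{d/2},N^{-1/2}\}, & \delta>N^{-1},\\
\delta^{(d+k)/2}N^{s(k)/2}, & N^{-k-1}<\delta\le N^{-k},
\end{cases}
\end{equation}
where $1\le k<d$. Larger $s$ are treated in~\cite[Theorems~3.2, 3.7 and~3.8]{BCS}. Earlier, Demeter and Langowski~\cite{DeLa} had obtained bounds for cubes when $d\le5$.

More is known when only the leading coefficient is restricted, that is, when $\bdelta=(1,\ldots,1,\delta)$. The sharp bound was conjectured by Demeter, Guth and Wang~\cite{DGW}. It was proved for $d=3$ by Guth and Maldague~\cite{GM}, with a complement by Maldague and Oh~\cite{MO}, and recently for all $d\ge4$ by Jeong and Oh~\cite{JO}. For $d=4$ and certain boxes with two short sides, sharp bounds appear in~\cite{Bour2,Dem,FFGH,Gli}. Oh and Yeon~\cite{OY} restrict the variable $x_{d-1}$ alone, and Wooley~\cite{Wool4} has settled the case in which $x_1$ is omitted.

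\subsection{Previous conjectures}
The following is~\cite[Conjectures~8.1 and~8.2]{Wool3}. The case of cubes is~\cite[Conjecture~2.1]{BCS}.

\begin{conj}[Wooley]\label{conj:W}
Let $\mathfrak B\subseteq[0,1)^d$ be measurable. If $2s\ge s(d)+2$ or $\mes\mathfrak B\gg N^{1-s(d)/2}$, then
$$
\int_{\mathfrak B}|S_d(\vx;\bm1,N)|^{2s}d\vx\le N^{o(1)}\bigl(N^s\mes\mathfrak B+N^{2s-s(d)}\bigr).
$$
\end{conj}

Next, let $\sigma_d$ be the piecewise linear function on $[0,d]$ with $\sigma_d(k)=s(d)-s(d-k)$ at the integers. For weights of modulus one, \cite[Conjecture~2.4]{BCS}, which extends a conjecture from~\cite{DeLa}, predicts that
\begin{equation}\label{eq:BCSconj}
I_{s,d}(\delta,\bxi;\va,N)\le\delta^{d-\alpha}N^{s+o(1)}\bigl(1+N^{s-\sigma_d(\alpha)}\bigr)\qquad(0\le\alpha\le d).
\end{equation}

\section{New bounds}

\subsection{Mean values over cubes}
Define
$$
\cM_{s,d}(\delta;N)=\max_{1\le X\le N}X^{2s}\prod_{j=1}^d\min\{\delta,X^{-j}\}.
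$$
Our main result is as follows.

\begin{theorem}\label{thm:cube}
Let $d\ge4$, $s>0$ and $0<\delta\le1$. Then both $I^*_{s,d}(\delta;N)$ and $I^\sharp_{s,d}(\delta;N)$ are equal to
\begin{equation}\label{eq:main}
N^{o(1)}\bigl(\delta^dN^s+\cM_{s,d}(\delta;N)\bigr).
\end{equation}
The same holds for $d=2,3$ outside the ranges
\begin{equation}\label{eq:except}
\begin{array}{lll}
d=2,& 1<s<2,& N^{-1}<\delta<N^{-1/2};\\
d=3,& 3<s<7/2,& N^{-1}<\delta<N^{-5/6}.
\end{array}
\end{equation}
In these ranges~\eqref{eq:main} is a lower bound, and it becomes an upper bound after adding $\delta^{s(d)+1-2s}N^{1+o(1)}$.
\end{theorem}

When the first term dominates, the position of the cube plays no role.

\begin{cor}\label{cor:flat}
Let $d\ge4$ and $s\ge1$. If $\cM_{s,d}(\delta;N)\le\delta^dN^s$, then also $I^\flat_{s,d}(\delta;N)=\delta^dN^{s+o(1)}$.
\end{cor}

For example, if $\delta=N^{-\tau}$ with $0\le\tau\le1$, then the hypothesis on $\cM_{s,d}$ holds precisely when $s\le s(d)-d\tau$.

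\subsection{Mean values over boxes}
For large moments we can treat many other boxes, in every degree.

\begin{theorem}\label{thm:box}
Let $d\ge2$, $2s\ge s(d)+1$ and $1\ge\delta_1\ge\ldots\ge\delta_d>0$. Then both $I^*_{s,d}(\bdelta;N)$ and $I^\sharp_{s,d}(\bdelta;N)$ are equal to
$$
N^{o(1)}\biggl(\delta_1\cdots\delta_dN^s+N^{2s}\prod_{j=1}^d\min\{\delta_j,N^{-j}\}\biggr).
$$
\end{theorem}

We show in Section~\ref{sec:limits} that the threshold $s(d)+1$ cannot be lowered for any $d$. Combining the theorem with H\"older's inequality from the exponent $2s=s(d)+1$, we obtain the following.

\begin{cor}\label{cor:W}
Let $d\ge2$ and $1\ge\delta_1\ge\ldots\ge\delta_d>0$. If $2s\ge s(d)+1$ or $\delta_1\cdots\delta_d\ge N^{(1-s(d))/2}$, then
$$
I^*_{s,d}(\bdelta;N)\le N^{o(1)}\bigl(\delta_1\cdots\delta_dN^s+N^{2s-s(d)}\bigr).
$$
In particular, Conjecture~\ref{conj:W} holds for all such boxes.
\end{cor}

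\subsection{Discussion and comparison of the results}
For $d\ge4$, $s\le s(d)/2$ and $\delta\ge N^{-1}$, Theorem~\ref{thm:cube} replaces~\eqref{eq:BCS} by $\delta^dN^{s+o(1)}$. It also implies~\eqref{eq:BCSconj} for $d\ge 4$, since $\prod_j\min\{\delta,X^{-j}\}\le\delta^{d-\alpha}X^{-\sigma_d(\alpha)}$, and it is often stronger. The table lists the exponent of $N$ in each bound for $d=4$, $s=5$ and $\delta=N^{-\tau}$.

\begin{center}
\begin{tabular}{|l||c|c|c|c|c|}
\hline
$\tau$ & $1/2$ & $1$ & $4/3$ & $2$ & $3$\\ \hline
The bound \eqref{eq:BCS} & $4$ & $3$ & $13/6$ & $1/2$ & $-5/2$\\
The conjecture \eqref{eq:BCSconj} & $11/3$ & $7/3$ & $13/9$ & $-1/3$ & $-3$\\
Theorem~\ref{thm:cube} & $3$ & $1$ & $-1/3$ & $-1$ & $-3$\\ \hline
\end{tabular}
\end{center}

\smallskip
The case $\delta_1=\ldots=\delta_{d-1}=1$ of Corollary~\ref{cor:W} contains the exponential sum estimate of Jeong and Oh~\cite{JO}. Applied to a cube of side $N^{-\tau}$ with $\tau\le1$, that estimate is sharp only for $s\ge s(d)-\tau$. The case $d=4$, $\delta_1=\delta_2=1$ of Theorem~\ref{thm:box} contains~\cite[Theorem~1.1]{FFGH}.

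The only deep result we use is the decoupling theorem of~\cite{BDG}, but several ideas come from earlier work. Lemma~\ref{lem:shift} shows that, on a short range of summation, a small box behaves modulo one like a full torus of lower dimension. This is related to Daemen's binomial descent~\cite{Dae} and to the use of periodicity in~\cite{Bour2,DeLa}. We then use the broad--narrow dichotomy of Bourgain and Guth~\cite{BG}, and a form of the high--low method with pruning of Guth, Maldague and Wang~\cite{GMW}. The plan of decoupling a square function in one dimension less is that of~\cite{GM,JO}, and Lemma~\ref{lem:dec} is modelled on refined decoupling~\cite{GIOW,CLPY}. The new difficulty is that the available dimension goes up and down with the scale. We keep track of it by means of the function $\Psi$ in~\eqref{eq:Psi}.

\section{A general upper bound}\label{sec:general}

Let $\bdelta\in(0,1]^d$ be arbitrary. We replace the box by the probability measure
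$$
d\mu(\vx)=\prod_{j=1}^d\frac{\delta_j\,dx_j}{\pi(\delta_j^2+x_j^2)}
$$
on $\R^d$. Call $\vy$ \emph{admissible} if $|y_j|\le\delta_j$ for all $j$. For such $\vy$ and any $F\ge0$,
\begin{equation}\label{eq:inv}
\int F(\vx+\vy)\,d\mu(\vx)\asymp\int F\,d\mu .
\end{equation}
For an interval $I$ of integers, put $f_I(\vx)=\sum_{n\in I}a_n\e(P_\vx(n))$, where always $|a_n|\le1$.

Define $\beta_j\le j$ by $\delta_jN^j=N^{\beta_j}$, let $\beta_1^*\ge\ldots\ge\beta_d^*$ be these numbers in decreasing order, and set
$$
\cF_r=[0,r)\cap\bigcup_{k=0}^{r-1}[k,\beta^*_{r-k})\qquad(1\le r\le d).
$$

\begin{prop}\label{prop:gen}
Let $s\ge1$ and $c_1,\ldots,c_d\in[0,1]$ satisfy $2s\ge1+\sum_r rc_r$. Then for every interval $I\subseteq[N,2N]$ we have
$$
\int|f_I|^{2s}d\mu\le N^{s+o(1)}\max_{0\le\lambda\le1}N^{s\lambda-\sum_r c_r\mes(\cF_r\cap[0,r\lambda])}.
$$
\end{prop}

The proof occupies Sections~\ref{sec:shift}--\ref{sec:prop}. For the boxes of interest to us, the maximum is attained at an endpoint.

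\begin{cor}\label{cor:mono}
If in addition $\delta_1\ge\ldots\ge\delta_d$, then
$$
\int|f_I|^{2s}d\mu\le N^{o(1)}\bigl(N^s+N^{2s-\sum_r c_r\mes\cF_r}\bigr).
$$
Moreover, $\sum_r\mes\cF_r=\sum_j(\beta_j)_+$.
\end{cor}

\begin{proof}
Let $\nu(u)=\#\{j:\beta_j>u\}$. For $0\le u<d$ we have $\nu(u)\le d-\lfloor u\rfloor$, and $u\in\cF_r$ if and only if $\lfloor u\rfloor<r\le\lfloor u\rfloor+\nu(u)$. Hence $u$ lies in exactly $\nu(u)$ of the sets $\cF_r$, and integration gives the last assertion.

The ordering of the $\delta_j$ gives $\beta_j\le\beta_{j-1}+1$. If $u\ge0$ and $j$ is the least index with $\beta_j>u+1$, then $j\ge2$ and $u<\beta_{j-1}\le u+1$, so that $\nu(u)\ge\nu(u+1)+1$. Thus $u+1\in\cF_r$ implies $u\in\cF_r$. It follows that $\cF_r\cap[k,k+1)=[k,k+l_k)$ with $l_0\ge l_1\ge\ldots\ge l_{r-1}$, and therefore
$$
\mes(\cF_r\cap[0,r\lambda])\ge\int_0^{r\lambda}l_{\lfloor u\rfloor}\,du\ge\lambda\mes\cF_r .
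$$
We insert this in Proposition~\ref{prop:gen}.
\end{proof}

\section{Transition to local Vinogradov systems}\label{sec:shift}

\subsection{Parameters}
Under the hypotheses of Proposition~\ref{prop:gen}, put
$$
p=2s,\qquad q'=\sum_rc_r,\qquad q=p-q'.
$$
Then $q\ge1+\sum_r(r-1)c_r\ge q'$, and in particular $q\ge s$.

Fix a large integer $b$ and set
$$
m=b^3,\qquad\omega=4/b,\qquad K=\lceil N^{1/m}\rceil,\qquad D=K^b,\qquad L=D^b\asymp N^{1/b}.
$$
Until the end of Section~\ref{sec:prop}, implied constants may depend on $b$, and $N$ is large in terms of $b$. However, \emph{constants that appear in exponents depend only on $d$ and $s$}.

A \emph{level} is a number $\lambda\in m^{-1}\Z\cap[\omega,1]$. An interval of level $\lambda$ is a set of $K^{m(1-\lambda)}\asymp N^{1-\lambda}$ consecutive integers in $[N,3N]$. If $\lambda<1$, it splits into $K$ \emph{children} of level $\lambda+1/m$. Descendants and ancestors are defined accordingly. Let $E(\lambda)$ be the supremum of $\int|f_I|^pd\mu$ over all intervals of level $\lambda$ and all weights.

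Finally, put $\cG_r=\bigcup_{k=0}^{r-1}[k+\omega,\beta^*_{r-k}-\omega]$, so that $\mes(\cF_r\setminus\cG_r)\le2d\omega$, and define
\begin{equation}\label{eq:Psi}
\Psi(\lambda,\kappa)=\sum_{r=1}^dc_r\mes\bigl(\cG_r\cap[0,\kappa+(r-1)\lambda]\bigr).
\end{equation}
By the choice of $q$ and $q'$,
\begin{equation}\label{eq:monotone}
(q-1)\lambda+q'\kappa-\Psi(\lambda,\kappa)\ \text{ is non-decreasing in each variable.}
\end{equation}

\subsection{Maximal sums}
Let $f_I^*=\max_H|f_H|$, where $H$ runs over all subintervals of $I$. Completion of sums gives
\begin{equation}\label{eq:compl}
f_I^*(\vx)\le\int_0^1|f_I(x_1+\alpha,x_2,\ldots,x_d)|\min\{\#I,\|\alpha\|^{-1}\}\,d\alpha .
\end{equation}
Hence, for $I$ of level $\lambda$,
\begin{equation}\label{eq:max}
\int(f_I^*)^pd\mu\ll(\log N)^pE(\lambda).
\end{equation}
We also use partial summation in the following form. Suppose that the terms of $f_I$ are multiplied by $\e(\psi(n))$, where $\psi$ is real, vanishes at some point of $I$, and has total variation at most $\eta$ on $I$. Then both $f_I$ and $f_I^*$ change by $O(\eta f_I^*)$.

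\subsection{Shifts with a prescribed phase}
If $I$ has length $M$ and first element $n_0$, we call $t_n=(n-n_0)/M$ the \emph{local coordinate} on $I$.

\begin{lemma}\label{lem:shift}
Let $I$ be an interval of some level, of length $M$. Let $1\le r\le d$ and $Y\ge1$, and suppose that $U=Y(N/M)^r$ satisfies $L^{-2}\ll UN^{-u}\ll L^2$ for some $u\in\cG_r$. Let $g$ be a real polynomial of degree at most $r$ with coefficients $O(Y)$. Then there are an admissible $\vy$ and a real polynomial $\rho$, with $\rho'\ll YL^{-2}$ on $[0,1]$, such that
$$
P_\vy(n)\equiv g(t_n)+\rho(t_n)\pmod 1\qquad(n\in I).
$$
\end{lemma}

\begin{proof}
As $u\in\cG_r$, there are $0\le k<r$ with $u\ge k+\omega$ and a set $\cS$ of $\nu=r-k$ indices $j$ with $\beta_j\ge u+\omega$. These indices exceed $k$, because $\beta_j\le j$. Since $N^\omega\asymp L^4$,
\begin{equation}\label{eq:U}
N^k\ll UL^{-2},\qquad UN^{-j}\ll\delta_jL^{-2}\quad(j\in\cS).
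\end{equation}

Write $n=n_0(1+v)$. We claim the following for $0\le i\le k$. If $R$ is a real polynomial of degree at most $d$ with coefficients $O(V)$, where $V\ge N^i$, then
$$
R(v)=\sum_{j\in\cS}y_jn^j+T(n)+e_0+\sum_{\nu<l\le d}e_lv^l ,
$$
where $T$ has integer coefficients, $y_j\ll VN^{-j}$, $e_l\ll V$ for all $l>\nu$, and $e_l\ll N^{l-\nu}$ for $\nu<l\le\nu+i$.

Let $\cS'=\cS\cup\{1,\ldots,i\}$. The square matrix with entries $\binom jl$, for $j\in\cS'$ and $1\le l\le\nu+i$, reduces to a Vandermonde matrix and is invertible. We can therefore choose real $y_j\ll VN^{-j}$ so that $\sum_{j\in\cS'}y_jn_0^j(1+v)^j$ and $R(v)$ have the same coefficients of $v,\ldots,v^{\nu+i}$. This proves the claim for $i=0$. For $i\ge1$, we put the integer parts of $y_1,\ldots,y_i$ into $T$. The fractional parts give a polynomial in $v$ with coefficients $O(N^i)$, to which we apply the case $i-1$ with $V=N^i$. The claim follows by induction.

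Now take $i=k$, $V=U$ and $R(v)=g(vn_0/M)$, and put $y_j=0$ for $j\notin\cS$. By~\eqref{eq:U}, the vector $\vy$ is admissible. Let $\rho(t)=-e_0-\sum_{l>\nu} e_l(Mt/n_0)^l$. For $\nu<l\le r$, the coefficient of $t^l$ is
$$
\ll M^lN^{-\nu}\le M^rN^{k-r}=YN^k/U\ll YL^{-2}.
$$
For $l>r$ it is $\ll U(M/N)^{r+1}=YM/N\ll YL^{-4}$.
\end{proof}

\section{Two local inequalities}

\subsection{A multilinear estimate}
Let $I$ be an interval of level $\lambda\le1-1/b$ with local coordinate $t_n$, and fix $\vx$ and $1\le r\le d$. For each of the $L$ descendants $J$ of level $\lambda+1/b$, put
\begin{equation}\label{eq:FJ}
F_J(\vz)=\sum_{n\in J}a_n\e\bigl(P_\vx(n)+\vz\cdot\gamma_r(t_n)\bigr)\qquad(\vz\in\R^r).
\end{equation}
By partial summation, this sum and all its subsums over intervals are $O((1+|\vz|/L)f_J^*(\vx))$. The next lemma is a form of the standard multilinear restriction estimate for curves.

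\begin{lemma}\label{lem:multi}
Let $I_1,\ldots,I_r$ be distinct, pairwise non-adjacent children of $I$. For each $i$, let $\cJ_i$ be a family of at most $k_i$ of the intervals $J\subseteq I_i$, each with $f_J^*(\vx)\le2A_i$. Then
$$
L^{-r}\int_{[-L,L]^r}\prod_{i=1}^r\Bigl|\sum_{J\in\cJ_i}F_J(\vz)\Bigr|^{p/r}d\vz\ll K^{O(1)}\prod_{i=1}^r\bigl(k_i^{\max\{s,p-r\}}A_i^p\bigr)^{1/r}.
$$
\end{lemma}

\begin{proof}
Take a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]^r$ and $\widehat\psi$ of compact support. For $J_i\in\cJ_i$, the function $\psi(\vz/L)F_{J_1}(\vz)\cdots F_{J_r}(\vz)$ has Fourier support within $O(1/L)$ of $\sum_i\gamma_r(t_i)$, where $t_i$ is the coordinate of a point of $J_i$.

For two such tuples, $\sum_i(\gamma_r(t_i)-\gamma_r(t_i'))=\sum_i(t_i-t_i')\mathbf v_i$, where $\mathbf v_i$ is the mean of $\gamma_r'$ between $t_i'$ and $t_i$. The determinant of the $\mathbf v_i$ is $r!$ times an average of Vandermonde determinants of the same sign, so its absolute value is $\gg K^{-r^2}$. Hence each of the Fourier supports meets $O(K^{O(1)})$ others. Plancherel's theorem now shows that the mean square of $\prod_i\sum_{J\in\cJ_i}F_J$ on $[-L,L]^r$ is $\ll K^{O(1)}\prod_ik_iA_i^2$. We finish by H\"older's inequality if $p\le2r$, and by the pointwise bound $O(\prod_ik_iA_i)$ otherwise.
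\end{proof}

\subsection{Decoupling with weights and a threshold}
For $1\le i\le K$, let $\Theta_i\subseteq\R^r$ be the parallelepiped
$$
\Bigl\{\gamma_r(i/K)+\sum_{l=1}^rv_l\gamma_r^{(l)}(i/K):~|v_l|\le K^{-l}\Bigr\}.
$$
It contains $\gamma_r(t)$ for $(i-1)/K\le t\le i/K$. The decoupling theorem of~\cite{BDG} (see~\cite{GLYZ} for the formulation with parallelepipeds) states the following. If each $g_i$ has Fourier support in the concentric double of $\Theta_i$, then for every $\varepsilon>0$,
\begin{equation}\label{eq:BDG}
\Bigl\|\sum_ig_i\Bigr\|_{2s(r)}\ll_\varepsilon K^\varepsilon\Bigl(\sum_i\|g_i\|_{2s(r)}^2\Bigr)^{1/2}.
\end{equation}

Put $Z=K^d$ and $Q=p+d^2$, and define
$$
\Phi_\eta(F,w)=(|F|-\eta w)_+^Q\,w^{q-Q},\qquad \Phi_\eta(0,0)=0 .
$$

\begin{lemma}\label{lem:dec}
Let $0\le r<d$ and $\eta\ge1/D$. For $1\le i\le K$, let $F_i(\vz)=\sum_t\alpha_t\e(\vz\cdot\gamma_r(t))$ be a finite sum over points $t\in[(i-1)/K,i/K]$, with $\sum_t|\alpha_t|\le w_i$. Then, for some constant $C_0=C_0(d)$,
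$$
\int_{[-Z,Z]^r}\Phi_{C_0\eta}\Bigl(\sum_iF_i,\sum_iw_i\Bigr)d\vz\ll K^{(q-1-s(r))_++1/b}\sum_i\int_{[-2Z,2Z]^r}\Phi_\eta(F_i,w_i)\,d\vz .
$$
When $r=0$, the $F_i$ are constants and there is no integration.
\end{lemma}

\begin{proof}
We discard the indices with $w_i=0$ and put $w=\sum_iw_i$. Suppose first that $r\ge1$. Let $\widehat\phi_i$ be an affine image of a fixed bump function, equal to $1$ on $\Theta_i$ and supported in its double. Then $F_i=F_i*\phi_i$ and $\|\phi_i\|_1\ll_d1$. Since $Z\ge K^{r+1}$, rapid decay shows that the integral of $|\phi_i|$ outside $[-Z,Z]^r$ is at most $1/D$.

Let $u_i$ have modulus $(|F_i|-\eta w_i)_+$ and the same argument as $F_i$ on $[-2Z,2Z]^r$, and let it vanish elsewhere. On $[-Z,Z]^r$ we then have $|F_i-u_i*\phi_i|\le C_0\eta w_i$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\Bigl\|\sum_iu_i*\phi_i\Bigr\|_Q^Q\ll K^{(q-1-s(r))_++1/b}\sum_i(w_i/w)^{q-Q}\|u_i\|_Q^Q .
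\end{equation}

Put $v_i=\max\{w_i/w,1/K\}$, so that $\sum_iv_i\le2$, and consider the linear map $T(h_1,h_2,\ldots)=\sum_iv_ih_i*\phi_i$. It is bounded on $L^\infty$. By~\eqref{eq:BDG} and H\"older's inequality, the estimate
$$
\|T(h_1,h_2,\ldots)\|_P^P\ll K^{1/b}\sum_iv_i^{1+s(r)}\|h_i\|_P^P
$$
holds for $P=2s(r)$. By the Riesz--Thorin theorem, with the fixed weights $v_i^{1+s(r)}$, it holds for $P=Q$ as well. Take $h_i=u_i/v_i$. Since $1/K\le v_i\le1$ and $Q\ge q$, we have
$$
v_i^{1+s(r)-Q}\le K^{(q-1-s(r))_+}v_i^{q-Q}\le K^{(q-1-s(r))_+}(w_i/w)^{q-Q},
$$
and~\eqref{eq:goal} follows. For $r=0$ we omit the convolutions, and the bound for $T$ is just H\"older's inequality.
\end{proof}

\section{Proof of Proposition~\ref{prop:gen}}\label{sec:prop}

In the next three lemmas, $I$ is an interval of level $\lambda<1-1/b$ and length $M$, and all other intervals are $I$ itself or its descendants. For $A\ge1$, let $k_A(\vx)$ be the number of $J$ of level $\lambda+1/b$ with $A\le f_J^*(\vx)<2A$. Thus $k_A\le L$.

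\subsection{Reduction to counting large short sums}

\begin{lemma}\label{lem:first}
We have
\begin{align*}
\int|f_I|^pd\mu\ll{}& KE(\lambda+1/m)+L^{O(1)}\\
&+K^{O(1)}N^{q'/b-\Psi(\lambda,\lambda+1/b)+\Psi(\lambda,\lambda)}\sup_{A\ge1}A^p\int k_A^q\,d\mu .
\end{align*}
\end{lemma}

\begin{proof}
Let $r$ be the largest index for which $\cG_r$ meets $[r\lambda,r\lambda+1/b]$, with $r=0$ if there is none. Then
$$
\Psi(\lambda,\lambda+1/b)-\Psi(\lambda,\lambda)\le\frac1b\sum_{l\le r}c_l\le\frac1b\min\{q',r\}.
$$
So it suffices to prove the lemma with $L^{(q'-r)_+}$ in place of the power of $N$. Below, $A$ and $A_i$ run over the $O(\log N)$ powers of two in $[1,N]$. If $r=0$, we use $|f_I|\ll L+\sum_AAk_A$ and $k_A^p\le L^{q'}k_A^q$.

Suppose that $r\ge1$. Let $\Gamma(\vx)$ be the maximum of $\min_i|f_{I_i}(\vx)|$ over all tuples $I_1,\ldots,I_r$ as in Lemma~\ref{lem:multi}. The children $H$ of $I$ with $|f_H|<|f_I|/(2K)$ contribute at most $|f_I|/2$ to $f_I$. The remaining children either number fewer than $2r$ or contain such a tuple. Hence
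$$
|f_I|\le4r\max_H|f_H|+2K\Gamma .
$$
The first term contributes $O(KE(\lambda+1/m))$.

For $\vz\in[-L,L]^r$, apply Lemma~\ref{lem:shift} with $Y=L$ and $g(t)=\vz\cdot\gamma_r(t)$ to obtain a shift $\vy$. The variation of $\rho$ is $O(1/L)$. In the notation~\eqref{eq:FJ}, partial summation gives
$$
|f_{I_i}(\vx+\vy)|\ll\Bigl|\sum_{J\subseteq I_i}F_J(\vz)\Bigr|+L^{-1}\sum_{J\subseteq I_i}f_J^*(\vx).
$$
Let $F_{i,A}$ be the sum of the $F_J$ with $J\subseteq I_i$ and $A\le f_J^*(\vx)<2A$. Then
$$
\Gamma(\vx+\vy)^p\ll L^p+\sum_AA^pk_A(\vx)^q+(\log N)^p\sum_{I_1,\ldots,I_r}\ \sum_{A_1,\ldots,A_r}\ \prod_{i=1}^r|F_{i,A_i}(\vz)|^{p/r}.
$$
We integrate over $\vx$ and remove $\vy$ by~\eqref{eq:inv}. Then we average over $\vz$ and apply Lemma~\ref{lem:multi}. The result follows, since $q\ge s$ and $k_A\le L$ imply that $k_A^{\max\{s,p-r\}}\le L^{(q'-r)_+}k_A^q$.
\end{proof}

\subsection{Correlations of short sums}
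Fix $A\ge1$. For any interval $J$, define the truncated quantities
$$
\varphi_J=\frac{f_J}{\max\{A,f_J^*\}},\qquad w_J=\min\{1,f_J^*/A\}^2,
$$
so that $|\varphi_J|^2\le w_J$. Consider levels $\lambda\le\kappa'<\kappa\le\kappa'+1/b^2$ and an integer $1\le h<D$. For $J$ of level $\kappa$, let $J^+$ be its translate by $h\,\#J$. For $H$ of level at most $\kappa'$, put
$$
W_H=\sum_{J\subseteq H}w_J,\qquad G_H=G_{H,h}=\sum_{J\subseteq H}\varphi_{J^+}\overline{\varphi_J}.
$$
Both sums run over intervals of level $\kappa$. The second is restricted to those $J$ for which $J$ and $J^+$ have the same ancestor of level $\kappa'$. The moduli of the terms of $G_H$ add up to at most $W_H$. If $H$ has level less than $\kappa'$, then $G_H$ and $W_H$ are the sums of the corresponding quantities for its children.

\begin{lemma}\label{lem:corr}
Let $\Omega$ be the set of $\vx$ for which $|G_I|\ge K^{d+1}W_I/h$. Then
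$$
A^p\int_\Omega W_I^q\,d\mu\ll D^{O(1)}N^{(q+1/b)(\kappa-\lambda)-\Psi(\kappa,\kappa)+\Psi(\lambda,\kappa)}E(\kappa).
$$
\end{lemma}

\begin{proof}
We may assume that $h\ge K^{d+1}=KZ$ and that the sum $G_I$ is not empty, since otherwise the integral vanishes. Let $H$ have level $\lambda'\in[\lambda,\kappa')$. Let $r$ be the largest index such that $\kappa+(r-1)v\in\cG_r$ for some $v\in[\lambda',\lambda'+1/m]$, with $r=1$ if there is none. We claim that there is $C\ll1$ such that, for all $\eta\ge Z/h$,
\begin{equation}\label{eq:step}
\int\Phi_{C\eta}(G_H,W_H)\,d\mu\ll K^{(q-1-s(r-1))_++1/b}\sum_{H'}\int\Phi_\eta(G_{H'},W_{H'})\,d\mu ,
\end{equation}
where $H'$ runs over the children of $H$. For $r=1$ this is Lemma~\ref{lem:dec} in dimension zero, so let $r\ge2$.

Use the local coordinate on $H$. Let $t_J$ be its value at the first element of $J$, and let $\Delta=h\,\#J/\#H\le1$, so that $t_{J^+}=t_J+\Delta$. Given $\vz\in[-2Z,2Z]^{r-1}$, we solve a triangular system to find a polynomial $g$ of degree at most $r$, with coefficients $O(Z/\Delta)$, such that
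$$
g(t+\Delta)-g(t)=\vz\cdot\gamma_{r-1}(t).
$$
With $Y=Z/\Delta$ we have $Y(N/\#H)^r\asymp(Z/h)N^{\kappa+(r-1)\lambda'}$. Hence Lemma~\ref{lem:shift} applies to $H$ and yields $\vy$ and $\rho$. On each $J$ the variation of $g+\rho$ is $O(Y\#J/\#H)=O(Z/h)$. Moreover, $\rho(t_{J^+})-\rho(t_J)\ll ZL^{-2}\le Z/h$. Put
$$
F_{H'}(\vx,\vz)=\sum_{J\subseteq H'}\varphi_{J^+}(\vx)\overline{\varphi_J(\vx)}\e(\vz\cdot\gamma_{r-1}(t_J)),
$$
with the same range of summation as in $G_{H'}$. Since $Z/h\le1/K$, partial summation shows that $w_J(\vx+\vy)$ lies between $w_J(\vx)/2$ and $2w_J(\vx)$, and that
$$
\varphi_J(\vx+\vy)=\e\bigl(g(t_J)+\rho(t_J)\bigr)\varphi_J(\vx)+O\bigl(w_J(\vx)^{1/2}Z/h\bigr).
$$
Consequently $|G_{H'}(\vx+\vy)-F_{H'}(\vx,\vz)|\le C_1\eta W_{H'}(\vx)$ for some $C_1\ll1$. With $C_2=C_1+2$ and $C=2C_1+2C_0C_2$, we deduce that
\begin{align*}
\Phi_{C\eta}\bigl(G_H(\vx+\vy),W_H(\vx+\vy)\bigr)&\ll\Phi_{C_0C_2\eta}\Bigl(\sum_{H'}F_{H'}(\vx,\vz),W_H(\vx)\Bigr),\\
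\Phi_{C_2\eta}\bigl(F_{H'}(\vx,\vz),W_{H'}(\vx)\bigr)&\ll\Phi_\eta\bigl(G_{H'}(\vx+\vy),W_{H'}(\vx+\vy)\bigr).
\end{align*}
Integrate both inequalities over $\vx$ and remove $\vy$ by~\eqref{eq:inv}. Average the first over $\vz\in[-Z,Z]^{r-1}$ and the second over $\vz\in[-2Z,2Z]^{r-1}$. Lemma~\ref{lem:dec}, applied in dimension $r-1$ for each $\vx$, links the two and gives~\eqref{eq:step}.

By the choice of $r$,
$$
\Psi(\lambda'+1/m,\kappa)-\Psi(\lambda',\kappa)\le\frac1m\sum_{l\le r}(l-1)c_l\le\frac1m\min\{q-1,s(r-1)\}.
$$
We iterate~\eqref{eq:step} over the at most $m$ levels from $\lambda$ to $\kappa'$, and then use~\eqref{eq:monotone} to replace $\kappa'$ by $\kappa$ in the exponent. This gives
$$
\int\Phi_{C^mZ/h}(G_I,W_I)\,d\mu\ll N^{(q-1+1/b)(\kappa-\lambda)-\Psi(\kappa,\kappa)+\Psi(\lambda,\kappa)}\sum_H\int W_H^q\,d\mu ,
$$
where $H$ now has level $\kappa'$. As $K\ge2C^m$ for large $N$, the integrand on the left is at least $D^{-Q}W_I^q$ on $\Omega$. On the right, since $2q\ge p$,
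$$
W_H^q\le D^q\sum_{J\subseteq H}w_J^q\le D^qA^{-p}\sum_{J\subseteq H}(f_J^*)^p .
$$
There are $O(N^{\kappa-\lambda})$ intervals $J$ in all, so~\eqref{eq:max} completes the proof.
\end{proof}

\subsection{Many large sums force a correlation}

\begin{lemma}\label{lem:descent}
For every $A\ge1$ we have
$$
A^p\int k_A^q\,d\mu\ll L^{O(1)}M^s+\max_{\kappa>\lambda+1/b}N^{(q+O(1/b))(\kappa-\lambda)-\Psi(\kappa,\kappa)+\Psi(\lambda,\kappa)}E(\kappa),
$$
where the maximum is taken over levels.
\end{lemma}

\begin{proof}
At points with $A^2k_A\le L^{d+2}M$ we have $A^pk_A^q=(A^2k_A)^sk_A^{q-s}\le L^{O(1)}M^s$. Consider any other point $\vx$.

Let $\kappa_i=\min\{1,\lambda+1/b+i/b^2\}$ for $0\le i\le i_*$, where $i_*\le b^2$ is the first index with $\kappa_{i_*}=1$. Let $W_i$ be the sum of $w_J(\vx)$ over all $J$ of level $\kappa_i$, and put $B=K^{d+2}$. Intervals of level $1$ are single points, so
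$$
W_0\ge k_A>L^{d+2}M/A^2\ge B^{i_*}W_{i_*}.
$$
Thus there is a first index $i\ge1$ with $W_{i-1}>BW_i$. Write $\kappa'=\kappa_{i-1}$ and $\kappa=\kappa_i$. The quantity $w_J^{1/2}$ is subadditive in $J$, so $W_{i-1}\le DW_i$ by Cauchy's inequality. Since $LD^{i-1}\ll N^{\kappa-\lambda}$, we obtain
\begin{equation}\label{eq:kW}
k_A\le B^{i-1}DW_i\ll N^{(d+2)(\kappa-\lambda)/b}W_i .
\end{equation}

Let $H$ have level $\kappa'$, and let $J_1,J_2,\ldots$ be its descendants of level $\kappa$, in their natural order. Then
$$
w_H\ll\sum_lw_{J_l}+\max_{u\le v}\Bigl|\sum_{u\le l\le v}\varphi_{J_l}\Bigr|^2 .
$$
Indeed, this is trivial if $f^*_{J_l}\ge A$ for some $l$. Otherwise $f_{J_l}=A\varphi_{J_l}$ for every $l$, and any subinterval of $H$ consists of consecutive $J_l$ and at most two incomplete ones. We complete the sum over $l$ as in~\eqref{eq:compl}, apply Cauchy's inequality, sum over $H$ and expand the squares. This yields
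\begin{align*}
BW_i<W_{i-1}&\ll W_i+(\log N)^2\sup_{\alpha}\sum_H\Bigl|\sum_l\varphi_{J_l}\e(l\alpha)\Bigr|^2\\
&\ll(\log N)^2\Bigl(W_i+\sum_{1\le h<D}|G_{I,h}|\Bigr).
\end{align*}
As $(\log N)^3=o(K)$, there is some $h$ with $|G_{I,h}|\ge K^{d+1}W_i/h$. So $\vx$ lies in the set $\Omega$ of Lemma~\ref{lem:corr} for one of $O(D)$ pairs $(i,h)$. We conclude by~\eqref{eq:kW}, Lemma~\ref{lem:corr} and the bound $D\ll N^{(\kappa-\lambda)/b}$.
\end{proof}

\subsection{Concluding the proof}
Abbreviate $\Psi(\lambda,\lambda)$ to $\Psi(\lambda)$. We combine Lemmas~\ref{lem:first} and~\ref{lem:descent}. By~\eqref{eq:monotone}, for $\kappa>\lambda+1/b$ the exponent of $N$ in Lemma~\ref{lem:first} is at most $q'(\kappa-\lambda)-\Psi(\lambda,\kappa)+\Psi(\lambda)$. The terms $\Psi(\lambda,\kappa)$ then cancel, and for some $C=C(d,s)$ we obtain
\begin{equation}\label{eq:rec}
E(\lambda)\ll L^CN^{s(1-\lambda)}+\max_{\kappa>\lambda}N^{(p+C/b)(\kappa-\lambda)-\Psi(\kappa)+\Psi(\lambda)}E(\kappa).
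\end{equation}
Here the term $KE(\lambda+1/m)$ is covered by $\kappa=\lambda+1/m$, because $\Psi(\lambda+1/m)-\Psi(\lambda)\le(p-1)/m$. For $\lambda\ge1-1/b$ the first term of~\eqref{eq:rec} alone is a trivial bound.

There are at most $m$ levels, so downward induction on $\lambda$ gives
$$
E(\lambda)\ll L^C\max_{\kappa\ge\lambda}N^{(p+C/b)(\kappa-\lambda)-\Psi(\kappa)+\Psi(\lambda)+s(1-\kappa)}.
$$
In particular, $E(\omega)\ll N^{s+O(1/b)}\max_\kappa N^{s\kappa-\Psi(\kappa)}$. We can cover $[N,2N]$ by $O(N^\omega)$ disjoint intervals of level $\omega$, and replacing $\cG_r$ by $\cF_r$ costs a factor $N^{O(1/b)}$. Since $b$ is arbitrarily large, Proposition~\ref{prop:gen} follows. \qed

\section{Proofs of Theorems~\ref{thm:cube} and~\ref{thm:box}}

\subsection{Lower bounds}
The second and fourth moments of $S_d(\vx;\bm1,N)$ over the torus are $N$ and $O(N^2)$. By H\"older's inequality its $2s$-th moment is $\gg N^s$ for every $s>0$, and averaging over $\bxi$ gives $I^\sharp_{s,d}(\bdelta;N)\gg\delta_1\cdots\delta_dN^s$.

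Next, let $1\le X\le N$. If $0\le x_j\le X^{-j}/(8d)$ for all $j$, the sum over $n\le X$ has modulus $\gg X$. By~\eqref{eq:compl} and Minkowski's inequality, for $s\ge1/2$ we get
$$
X^{2s}\prod_{j=1}^d\min\{\delta_j,X^{-j}\}\ll(\log 2N)^{2s}I^\sharp_{s,d}(\bdelta;N).
$$
This proves the lower bounds in both theorems for $s\ge1/2$.

\subsection{Proof of Theorem~\ref{thm:box}}
For $s\ge1$, let $T(X)$ be the supremum of $\int|f_I|^{2s}d\mu$ over all $I\subseteq[X,2X]$ and all weights. A dyadic dissection gives
\begin{equation}\label{eq:dyadic}
I^*_{s,d}(\bdelta;N)\le\delta_1\cdots\delta_dN^{o(1)}\max_{2\le X\le N}T(X).
\end{equation}
Put $R(X)=X^{2s}\prod_j\min\{1,\delta_j^{-1}X^{-j}\}$. Corollary~\ref{cor:mono}, with $X$ in place of $N$ and all $c_r=1$, shows that $T(X)\le N^{o(1)}(X^s+R(X))$. Since $2s\ge s(d)$, the function $R$ is non-decreasing, and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:cube}}
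Suppose first that $s\ge1$, and keep the notation $T$ and $R$, now with all $\delta_j=\delta$. By~\eqref{eq:dyadic}, it suffices to bound each $T(X)$ by $N^{o(1)}(N^s+\max_{1\le X'\le N}R(X'))$.

Write $\delta=X^{-\tau}$. If $\tau\ge d$, then trivially $T(X)\ll X^{2s}=R(X)$. Otherwise put $\ell=d-\lfloor\tau\rfloor$ and $\theta=\tau-\lfloor\tau\rfloor$. With $X$ in place of $N$ we have $\beta_i^*=\ell+1-i-\theta$. Hence $\mes\cF_r=r$ for $r<\ell$, while $\mes\cF_\ell=\ell(1-\theta)$ and $\cF_r$ is empty for $r>\ell$. We apply Corollary~\ref{cor:mono} with $c_r=1$ for $r<\ell$ and $c_r=0$ for $r>\ell$.

If $2s\ge1+s(\ell)$, which always holds for $\ell=1$, we take $c_\ell=1$ and obtain $T(X)\le N^{o(1)}(X^s+R(X))$. If $1+s(\ell-1)\le2s\le1+s(\ell)$, we take $c_\ell=(2s-1-s(\ell-1))/\ell$ and obtain
\begin{equation}\label{eq:mid}
T(X)\le N^{o(1)}(X^s+X^{\chi}),\qquad\chi=1+\theta\bigl(2s-1-s(\ell-1)\bigr).
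\end{equation}

By H\"older's inequality, a bound $T(X)\le N^{o(1)}X^s$ passes to all smaller $s$. At $2s=1+s(\ell)$ we have $\chi=1+\theta\ell$. This is at most $s$ if $\ell\ge4$, or if $\ell\in\{2,3\}$ and $\theta\le\theta_\ell$, where $\theta_2=1/2$ and $\theta_3=5/6$. We also have $\chi\le s$ for $(\ell,s)=(2,1)$ and $(3,3)$. It remains to deal with the term $X^\chi$ when $\theta>\theta_\ell$ and
$$
\ell=2,\quad1<s<2,\qquad\text{or}\qquad\ell=3,\quad3<s<7/2 .
$$

Suppose that $d>\ell$. For $0\le i<\ell$, put $X_i=\delta^{-1/(d-i)}=X^{(d-\ell+\theta)/(d-i)}$. Then
$$
X^{(1+\theta)/(\ell+1-i)}\le X_i\le X,\qquad R(X_i)=X_i^{2s-s(i)}.
$$
For $\ell=2$, the identities
\begin{align*}
\tfrac13(1+\theta)\cdot 2s-\chi&=(2\theta-1)(1-2s/3),\\
\tfrac12(1+\theta)(2s-1)-\chi&=(1-\theta)(s-3/2)
\end{align*}
show that $X^\chi\le R(X_0)$ if $s\le3/2$, and $X^\chi\le R(X_1)$ if $s\ge3/2$. For $\ell=3$, the identity
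$$
\tfrac12(1+\theta)(2s-3)-\chi=(1-\theta)(s-5/2)
$$
shows that $X^\chi\le R(X_2)$. In particular, this settles all $d\ge4$.

Suppose that $d=\ell$. Then $\delta=X^{-\theta}>N^{-1}$ and
$$
X^\chi\le N\delta^{1+s(d-1)-2s}.
$$
If $\delta\ge N^{-\theta_d}$, this is at most $N^s$. Otherwise we are in one of the ranges~\eqref{eq:except}, and multiplication by $\delta^d$ gives the additional term in the theorem.

Finally, let $0<s<1$, and put $V=\max\{N^{1/2},\min\{N,\delta^{-1/d}\}\}$. For all $s\le1$ the expression~\eqref{eq:main} equals $\delta^dV^{2s}N^{o(1)}$. The upper bound therefore follows from the case $s=1$ by H\"older's inequality. By the lower bound for $s=1/2$, there is a cube on which the normalised $L^1$-norm of $S_d(\vx;\bm1,N)$ is at least $VN^{o(1)}$. Its normalised $L^2$-norm there is at most $VN^{o(1)}$. Another application of H\"older's inequality shows that its normalised $L^{2s}$-norm is at least $VN^{o(1)}$. \qed

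\subsection{Proof of Corollary~\ref{cor:flat}}
The upper bound is contained in Theorem~\ref{thm:cube}. Taking $X=\min\{N,\delta^{-1/d}\}$ in the hypothesis gives $\delta\ge N^{-d/2}$, so that $\delta N^{d-1}\to\infty$. Let $S=S_d(\vx;\bm1,N)$, and let $S'$ be its part with $n>N/2$. Fix a smooth function $\psi$ supported in $[0,1]$, with $0\le\psi\le1$ and $\psi\ne0$. We have $|n^d-n'^d|\gg|n-n'|N^{d-1}$ whenever $n'>N/2$, and hence
$$
\int S\,\overline{S'}\,\psi\Bigl(\frac{x_d-\xi_d}{\delta}\Bigr)dx_d=\delta N\bigl(\widehat\psi(0)/2+o(1)\bigr),
$$
uniformly in the other variables. The same holds with $S'$ in place of $S$. By Cauchy's inequality $I^\flat_{1,d}(\delta;N)\gg\delta^dN$, and H\"older's inequality gives the result for all $s\ge1$. \qed

\section{Further comments}

\subsection{Limits of the formulae}\label{sec:limits}
The following example is of the type found in~\cite{Dem,MO}. Suppose that $s\ge1$, $1\le Y\le N$ and $\delta_j\ge YN^{-j}$ for all $j$. Then
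\begin{equation}\label{eq:third}
I^*_{s,d}(\bdelta;N)\gg N^{2s-s(d)}Y^{(s(d)+1-2s)/d}.
\end{equation}
To see this, take $\lfloor N/M\rfloor$ disjoint intervals $(n_0,n_0+M]$ in $(0,N]$, where $M=\lfloor NY^{-1/d}\rfloor$. For a small constant $c>0$, the set of $\vx$ with $|P_\vx^{(l)}(n_0)|\le cM^{-l}$ for $1\le l\le d$ has measure $\gg M^{-s(d)}$ and lies in $\prod_j[-\delta_j/2,\delta_j/2]$. On this set the sum over $(n_0,n_0+M]$ has modulus $\gg M$. Attach independent random signs to the intervals. The expected $2s$-th moment of the resulting sum is at least the sum of the moments of its parts, which gives~\eqref{eq:third}.

With $\delta_j=YN^{-j}$ and $Y$ a small power of $N$, we see that the conclusion of Theorem~\ref{thm:box} fails whenever $2\le2s<s(d)+1$. With $Y=\delta N$, we see that~\eqref{eq:main} fails for $I^*_{s,d}$ at $(d,s,\delta)=(2,3/2,N^{-3/4})$ and $(3,13/4,N^{-11/12})$. Some exceptions in Theorem~\ref{thm:cube} are therefore necessary for both $d=2$ and $d=3$.

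\subsection{What remains open}
We have not determined the true order in the ranges~\eqref{eq:except}. For $d=2$, a construction of Bourgain~\cite{Bour1} indicates where the difficulty lies. Let $\delta\ge N^{-1}$ and $1\le M\le\delta^{-1/2}$. Choose arbitrary real numbers $\xi_n$, and let $\cA$ be the union of the thickened arithmetic progressions
$$
\{x_2\in[0,\delta]:~\|2nx_2+\xi_n\|\le1/M\}\qquad(N/2\le n\le N).
$$
Split $[N/2,N]$ into blocks of length about $cM$, and on the block starting at $n$ use the weights $a_{n+l}=\pm\e(l\xi_n)$, with one random sign for each block. The sum over this block has modulus $\gg M$ on the corresponding progression. Thus the expected second moment over $[0,\delta]\times\cA$ is $\gg\delta^2N$, and
$$
I^*_{s,2}(\delta;N)\gg\delta^2N^s(\delta/\mes\cA)^{s-1}\qquad(s\ge1).
$$
Square-root cancellation for any $s>1$ would therefore force $\mes\cA\ge\delta N^{o(1)}$. When $\delta N$ is a small power of $N$, this is a statement of arithmetic Kakeya type, compare~\cite{Bour1,GR}.

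Proposition~\ref{prop:gen} applies to boxes with arbitrary side lengths, but the maximum in it may then be attained at an interior point. For such boxes, and for general measurable sets, our argument does not establish Conjecture~\ref{conj:W}.

\end{document}
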